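\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\ex}{\mathrm e}
\newcommand{\vep}{\varepsilon}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title[Cauchy limits and large deviations for Kronecker sequences]{A telescoping approach to Cauchy limits and large deviations for Kronecker sequences}
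\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the points $x+n\alpha$, $n\le N$, on a torus of dimension $d\ge2$ when only $\alpha$ is random. For every polytope and every starting point $x$, the discrepancy divided by $(\log N)^d$ converges to a Cauchy law with an explicit scale. Dolgopyat and Fayad obtained such a limit for boxes after also randomizing the starting point, the side lengths and the directions of the sides. We further derive precise large deviations, uniformly over all levels between $(\log N)^d$ and $N$. Both results hold for ergodic sums of piecewise smooth functions. The proofs treat small denominators as clusters of a heavy-tailed sequence and use a telescoping sum over frequency scales.
\end{abstract}

\maketitle

\section{Background and motivation}\label{sec:intro}

Translations of the torus $\T^d=\R^d/\Z^d$ are a central example in several subjects, among them uniform distribution (Kuipers and Niederreiter \cite{KN}), discrepancy and numerical integration (Drmota and Tichy \cite{DT}) and limit theory for dynamical systems of zero entropy (Dolgopyat and Fayad \cite{DF15}). The basic object is the centered sum
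\begin{equation}\label{eq:D}
D_N=\sum_{n=1}^N f(x+n\alpha)-N\int_{\T^d}f(y)\,dy .
\end{equation}
If $f$ is an indicator function, $D_N$ is the discrepancy of the Kronecker sequence $(x+n\alpha)$ relative to a set. Kesten \cite{K60,K62} proved that, for an interval in $\T$ and uniformly distributed $(\alpha,x)$, the ratio $D_N/\log N$ has a Cauchy limit. His proof relies on continued fractions, which have no adequate substitute for $d\ge2$. Beck \cite{B} developed a Fourier method instead. He showed that for almost every $\alpha$ the maximal discrepancy over boxes is of order $(\log N)^d$, up to a power of $\log\log N$.

Dolgopyat and Fayad established limit laws in higher dimensions, for strictly convex bodies in \cite{DF14} and for boxes in \cite{DF20}. The latter result is our point of comparison; we recall it as Theorem~\ref{thm:DF}. It is derived from a Poisson limit theorem on the space of lattices; see Bj\"orklund and Gorodnik \cite{BG} for related Poisson approximations. That method requires the box to undergo a random linear deformation, and the starting point and the side lengths are random as well. This leaves three natural questions; cf.\ the open problems in the survey \cite{DF15}. Does the Cauchy law hold for a given box, for instance one with sides parallel to the axes? Does it hold for other polytopes? What are the large deviations of $D_N$? We are not aware of earlier answers for $d\ge2$. We answer all three, for every starting point and without Diophantine assumptions.

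Our method comes from the theory of heavy-tailed time series. Davis and Hsing \cite{DH} described sums of such series through their clusters of large values. Mikosch and Wintenberger \cite{MW}, building on Jakubowski \cite{J93,J97} and Jakubowski and Kobus \cite{JK}, turned this description into a large deviations scheme. One discards the small values, verifies an anti-clustering condition, and uses a telescoping sum to reduce the expectation of a functional to contributions of single clusters. Tail asymptotics and stable limits then come from the same calculation.

To see why this scheme is relevant, let $x=0$, write $e(t)=\ex^{2\pi\ii t}$, and let $c_k$ be the Fourier coefficients of $f$. Then $D_N=\sum_{k\ne0}c_k\sum_{n\le N}e(nk\cdot\alpha)$. If $y=k\cdot\alpha+l$ is small for some integer $l$, the inner sum is close to $(e(Ny)-1)/(2\pi\ii y)$. Since $y$ is uniformly distributed, these terms have tail index $1$. They occur in clusters, because $y$ is accompanied by its multiples. The cluster of a primitive vector $(k,l)\in\Z^{d+1}$ contributes about $\Phi_k(Ny)/y$, where
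\begin{equation}\label{eq:Phi}
\Phi_k(t)=\sum_{m\ne0}c_{mk}\,\frac{e(mt)-1}{2\pi\ii m}.
\end{equation}
This picture of small denominators is also the one used in \cite{K60,B,DF20}.

Unlike in \cite{MW}, there is no stationary sequence and no mixing assumption. We let the logarithm of the frequency in $\alpha$ play the role of time, as one does for lacunary series. Each cluster then has two times. At the first it is decided whether $y$ is small, and at the second the phase $Ny$ modulo $1$ is decided. Our telescoping sum passes through all these times in increasing order. It produces the asymptotic independence of clusters which, for time series, is supplied by a mixing condition. Anti-clustering and the bound for small values rest on a classical fact: $k\cdot\alpha$ and $k'\cdot\alpha$ are independent modulo $1$ unless $k$ and $k'$ are collinear; see Sprind\v zuk \cite{Sp}. This is why we need $d\ge2$.

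Section~\ref{sec:prel} introduces the class of functions and the constant appearing in the limits. The two main theorems are stated in Section~\ref{sec:main}. In Section~\ref{sec:appl} we apply them to polytopes, numerical integration and the mean discrepancy. Section~\ref{sec:proofs} contains the proofs, which do not use any of the limit theorems mentioned above.

\section{Preliminaries}\label{sec:prel}

\subsection{Piecewise smooth functions and flags}
We call $f:\T^d\to\R$ \emph{piecewise smooth} if
\[
f(y)=\sum_{r=1}^{r_0}\sum_{z\in\Z^d}(f_r\1_{P_r})(y+z),
\]
where the $P_r\subset\R^d$ are compact convex polytopes with non-empty interior and $f_r\in C^\infty(\R^d)$. Up to null sets, this includes the indicator of any polytope, convex or not.

A \emph{flag} $V$ is a sequence of subspaces $V_1\subset\dots\subset V_d=\R^d$ with $\dim V_j=j$. For each flag we fix an orthonormal basis $n_1,\dots,n_d$ such that $n_1,\dots,n_j$ span $V_j$. A chain of faces $\{v\}=F_0\subset F_1\subset\dots\subset F_d=P_r$ is \emph{parallel} to $V$ if $F_j$ has direction space $V_j$ for all $j$. Its \emph{sign} is $\prod_j\epsilon_j$, where $\epsilon_jn_j$ is the outer unit normal of $F_{j-1}$ in $F_j$. Let $\cV$ be the finite set of flags which have a parallel chain. For $V\in\cV$ we define a signed measure on $\T^d$ by
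\[
\nu_V=\sum_r\ \sum_{\text{chains of $P_r$ parallel to $V$}}\text{sign}\cdot f_r(v)\,\delta_{v\bmod\Z^d}.
\]
For indicators, its masses are invariants of Hadwiger type. These occur in the Fourier analysis of polytopes in Grepstad and Lev \cite{GL} and Lev and Liu \cite{LL}; see Skriganov \cite{Sk} for the use of flags in lattice point problems.

\subsection{The tail constant}
A function $p$ on $\Z^d$ is \emph{almost periodic} if it is a uniform limit of linear combinations of characters $k\mapsto e(k\cdot z)$. It then has a mean $\cM(p)$, the limit of its averages over large cubes. Let
\[
B(t)=-\sum_{m\neq0}\frac{e(mt)}{(2\pi\ii m)^{d+1}}=\frac{B_{d+1}(\{t\})}{(d+1)!},
\]
where $B_{d+1}$ is the Bernoulli polynomial. The functions
\[
p_V(k)=\int_0^1\Big|\int\big[B(t+k\cdot(x-v))-B(k\cdot(x-v))\big]\,\nu_V(dv)\Big|\,dt
\]
are almost periodic, being continuous functions of finitely many characters. With $\mu$ the M\"obius function, we put
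\begin{equation}\label{eq:gamma}
\gamma=\gamma(f,x)=\frac{2^{d-1}}{(d!)^2}\sum_{V\in\cV}\sum_{q=1}^\infty\frac{\mu(q)}{q^{d+1}}\,\cM\big(p_V(q\,\cdot)\big).
\end{equation}

\begin{lemma}\label{lem:pos}
We have $\gamma\ge0$. Moreover, $\gamma>0$ if and only if $\nu_V\ne0$ for some $V\in\cV$.
\end{lemma}
The proof is at the end of Section~\ref{sec:sums}.

\subsection{The Cauchy limit for random boxes}
We quote the main result of \cite{DF20} for comparison only.

\begin{theorem}[Dolgopyat and Fayad]\label{thm:DF}
Let $f$ be the indicator of the image of a box under a matrix close to the identity. Assume that $\alpha$ and $x$ are uniform on $\T^d$, that the side lengths and the matrix entries are uniform on small intervals, and that all these variables are independent. Then $D_N/(\log N)^d$ converges in distribution to a centered Cauchy law.
\end{theorem}

\section{Large deviations and Cauchy limits for Kronecker sequences}\label{sec:main}

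In both theorems $d\ge2$, the piecewise smooth function $f$ and the point $x\in\T^d$ are arbitrary and fixed, and $\gamma$ is given by \eqref{eq:gamma}.

\begin{theorem}\label{thm:ld}
Let $\alpha$ be uniform on $\T^d$. Consider intervals $I_N=[u_N^-,u_N^+]$ such that $u_N^-/(\log N)^d\to\infty$ and $u_N^+/N\to0$. Then, for either sign,
\[
\sup_{u\in I_N}\Big|\frac{u\,\P(\pm D_N>u)}{(\log(N/u))^d}-\gamma\Big|\to0,\qquad N\to\infty .
\]
\end{theorem}
We prove this in Section~\ref{sec:pld}.

\begin{theorem}\label{thm:cauchy}
Let $\alpha$ have any absolutely continuous distribution on $\T^d$. Then
\[
\E\exp\Big(\frac{\ii\lambda D_N}{(\log N)^d}\Big)\to\ex^{-\pi\gamma|\lambda|},\qquad\lambda\in\R .
\]
Thus $D_N/(\log N)^d$ converges to the centered Cauchy law with scale $\pi\gamma$.
\end{theorem}
We prove this in Section~\ref{sec:pcauchy}.

\begin{remark}
When $\gamma>0$, neither restriction on $I_N$ can be dropped. Levels of order $(\log N)^d$ are governed by Theorem~\ref{thm:cauchy}, and $|D_N|\le2N\sup|f|$. Since the piecewise smooth functions form a vector space, Theorem~\ref{thm:cauchy} also gives joint convergence for finitely many functions.
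\end{remark}

\begin{remark}
We make no claim for $d=1$, where the question of a fixed starting point goes back to Erd\H os \cite{E}. Nor do we treat the supremum of the discrepancy over all boxes.
\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Discrepancy relative to polytopes}

\begin{corollary}\label{cor:poly}
Let $d\geq2$ and let $f$ be the indicator of a convex polytope $P\subset(0,1)^d$ with non-empty interior. Then $\gamma(f,x)>0$ for every $x$, and $\gamma(f,x)$ has the same value for all but countably many $x$. In particular, Kesten's theorem holds for $P$: if $(\alpha,x)$ is uniform, $D_N/(\log N)^d$ has a non-degenerate Cauchy limit.
\end{corollary}

\begin{proof}
A chain parallel to $V$ is determined by its vertex, because $F_j=P\cap(v+V_j)$. Distinct vertices are distinct modulo $\Z^d$. Hence $\nu_V\ne0$, and Lemma~\ref{lem:pos} applies.

Outside a countable set, no positive multiple of $x$ lies in the group generated by $\Q^d$ and the vertices. For such $x$, Weyl's criterion shows that under $\cM$ the phase $qk\cdot x$ is uniform and independent of the phases $qk\cdot v$. So $\gamma$ does not depend on $x$. The last claim follows by dominated convergence.
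\end{proof}

\begin{example}
Consider the parallelepiped with vertices $z_0+\sum_{j\in S}z_j$, $S\subset\{1,\dots,d\}$. There are $d!$ flags, and each $\nu_V$ is the alternating sum of the point masses at the vertices. Assume that no non-trivial integer combination of $z_0-x,z_1,\dots,z_d$ lies in $\Q^d$. Writing $s_S=s_0+\sum_{j\in S}s_j$, we obtain
\[
\gamma=\frac{2^{d-1}}{d!\,\zeta(d+1)}\int_{\T^{d+2}}\Big|\sum_S(-1)^{|S|}\big[B(t+s_S)-B(s_S)\big]\Big|\,dt\,ds_0\cdots ds_d .
\]
Integration over the parameters recovers Theorem~\ref{thm:DF}. The same constant applies to almost every box with sides parallel to the axes.

Rational data change the constant. Take the square $[0,\frac12]^2$ and $x=0$. Then $p_V(k)=1/48$ if both coordinates of $k$ are odd, and $p_V(k)=0$ otherwise. Hence $\gamma=1/(168\,\zeta(3))$.
\end{example}

\subsection{Numerical integration}
Let $f$ be the periodic extension of a smooth function $f_1$ on $[0,1]^d$, and let $x=0$. Then $D_N/N$ is the error of the Kronecker quadrature rule. All vertices coincide on the torus, so $\nu_V=\pm\kappa\,\delta_0$ with $\kappa=\int_{[0,1]^d}\partial_1\cdots\partial_df_1$. Therefore
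\[
\gamma=\frac{2^{d-1}|\kappa|}{d!\,\zeta(d+1)}\int_0^1|B(t)-B(0)|\,dt .
\]
For instance,
\[
\frac1{(\log N)^2}\sum_{n\le N}\Big(\{n\alpha_1\}-\frac12\Big)\Big(\{n\alpha_2\}-\frac12\Big)
\]
converges to the Cauchy law with scale $\pi/(192\,\zeta(3))$.

\subsection{The mean discrepancy}

\begin{corollary}
In the setting of Theorem~\ref{thm:ld},
\[
\E|D_N|=\Big(\frac{2\gamma}{d+1}+o(1)\Big)(\log N)^{d+1}.
\]
\end{corollary}

\begin{proof}
Integrate the tail over $I_N$ with $u_N^-=(\log N)^d\log\log N$ and $u_N^+=N/\log\log N$. Levels below $u_N^-$ contribute at most $u_N^-$. Levels above $u_N^+$ contribute $O(N\,\P(|D_N|>u_N^+))=o(\log N)$.
\end{proof}

\section{Proofs}\label{sec:proofs}

After translating $f$ we may assume $x=0$. The symbols $\P$ and $\E$ refer to uniform $\alpha$. We fix a sequence of levels $u=u_N$ and write
\[
L=\log N,\qquad T=N/u,\qquad\Lambda=\log T,\qquad\text{assuming } u\ge L^d \text{ and } T\to\infty .
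\]
In particular $\Lambda\le L$. Limits are taken as $N\to\infty$, and $N$ is always large. Unless we say otherwise, constants in $\lesssim$ and $O(\cdot)$ depend only on $d$ and $f$.

The letter $k$ denotes a non-zero vector in $\Z^d$, and $g_k$ is the greatest common divisor of its coordinates. We write $\varphi$ for Euler's function and $\tau$ for the number of divisors.

\subsection{Fourier coefficients and lattice sums}\label{sec:sums}
Given $V\in\cV$, let $\xi_j=k\cdot n_j$ and let $\pi_j$ be the orthogonal projection onto $V_j$. Put
\[
w_V(k)=\prod_{j=1}^d(1+|\pi_jk|)^{-1},\qquad w(k)=\max_{V\in\cV}w_V(k).
\]
Since $|\pi_dk|=|k|\ge1$, we have for integers $1\le m'\le m$
\begin{equation}\label{eq:mult}
(m'/m)^d\,w(m'k)\le w(mk)\le\min(1,2m'/m)\,w(m'k).
\end{equation}

\begin{lemma}\label{lem:fourier}
We have $|c_k|\lesssim w(k)$. Suppose in addition that, for some $V\in\cV$,
\begin{equation}\label{eq:cone}
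|\xi_1|\ge\Lambda,\qquad|\xi_{j+1}|\ge\Lambda|\xi_j|,\quad 1\le j<d .
\end{equation}
Then $w_{V'}(k)\lesssim w_V(k)/\Lambda$ for $V'\ne V$, $w(k)=(1+O(1/\Lambda))\,|\xi_1\cdots\xi_d|^{-1}$, and
\begin{equation}\label{eq:asy}
c_k=\frac{\widehat\nu_V(k)}{(-2\pi\ii)^d\,\xi_1\cdots\xi_d}+O\Big(\frac{w(k)}\Lambda\Big),\qquad\widehat\nu_V(k)=\int e(-k\cdot v)\,\nu_V(dv).
\end{equation}
\end{lemma}

\begin{proof}
For a face $F$ of dimension $j$ and smooth $h$, let $I_F(h)=\int_Fh(y)e(-k\cdot y)\,dy$. Let $k_F$ be the projection of $k$ onto the direction space of $F$. If $k_F\ne0$, the divergence theorem gives
\begin{equation}\label{eq:div}
I_F(h)=\frac1{-2\pi\ii|k_F|^2}\Big(\sum_G(k\cdot n_G)\,I_G(h)-I_F(k_F\cdot\nabla h)\Big),
\end{equation}
where $G$ runs over the facets of $F$ and $n_G$ is the outer normal.

We claim that $|I_F(h)|$ is bounded by a constant times the sum of $\prod_{i\le j}(1+|k_{F_i}|)^{-1}$ over the chains $F_0\subset\dots\subset F_j=F$. The constant depends on finitely many derivatives of $h$. The claim is trivial if $|k_F|\le1$. Otherwise, apply \eqref{eq:div} $j$ times to the integral over $F$, and use induction on $j$ for the facets. The remaining integral over $F$ contributes $O(|k_F|^{-j})$, which is admissible because $|k_{F_i}|\le|k_F|$. The claim yields $|c_k|\lesssim w(k)$.

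Now assume \eqref{eq:cone}. For $V'\in\cV$ and $j\le d$, let $i$ be minimal with $V_j'\subset V_i$. Then $i\ge j$, and $i>j$ if $V_j'\ne V_j$. Choose a fixed unit vector $n\in V_j'$ with $n\cdot n_i\ne0$. By \eqref{eq:cone}, $|\pi_j'k|\ge|k\cdot n|\gtrsim|\xi_i|$. Together with $|\pi_jk|=|\xi_j|(1+O(\Lambda^{-2}))$, this proves the statements about $w$.

It also shows that $|k_F|\gtrsim\Lambda$ for all faces of positive dimension. We iterate \eqref{eq:div} down to the vertices and omit its last term at each step. By the claim, the total error is $O(w(k)/\Lambda)$. What remains is
\[
\sum_{V'\in\cV}\widehat\nu_{V'}(k)\prod_{j=1}^d\frac{\xi_j'}{-2\pi\ii|\pi_j'k|^2}.
\]
The flags $V'\ne V$ contribute $O(w(k)/\Lambda)$, and \eqref{eq:asy} follows.
\end{proof}

Let $\Omega_V\subset\R^d$ be defined by \eqref{eq:cone} and $|\xi_1\cdots\xi_d|\le T/\Lambda$. By the lemma, the sets $\Omega_V\cap\Z^d$ are disjoint, and $Tw(k)\ge\Lambda/2$ on them. Put
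\[
K=\{k:w(k)\ge1/T\},\qquad K^*=\Big\{k\in\bigcup_V\Omega_V:\ g_k\le\Lambda\Big\}\subset K .
\]
We write $K_+$ and $K_+^*$ for the vectors in these sets whose first non-zero coordinate is positive.

\begin{lemma}\label{lem:count}
For $S\ge2$ we have $\#\{k:w(k)\ge1/S\}\lesssim S(\log S)^{d-1}$ and
\[
\sum_{w(k)\ge1/S}\tau(g_k)w(k)\lesssim(\log S)^d,\qquad\sum_{w(k)<1/S}\tau(g_k)w(k)^2\lesssim\frac{(\log S)^{d-1}}S .
\]
Moreover, $\sum_{k\in K\setminus K^*}w(k)=o(\Lambda^d)$.
\end{lemma}

\begin{proof}
For integers $0\le i_1\le\dots\le i_d$, put $|i|=\sum_j i_j$ and consider the \emph{cell}
\[
C(V,i)=\{k:\ w(k)=w_V(k),\ 2^{i_j}\le1+|\pi_jk|<2^{i_j+1},\ 1\le j\le d\}.
\]
The cells cover $\Z^d\setminus\{0\}$. On a cell, $w(k)\asymp2^{-|i|}$ and $|k|\asymp2^{i_d}$.

A cell lies in a rectangular box with sides $2^{i_j+2}$. Hence it contains $O(\prod_j(1+2^{i_j}/q))$ points of $q\Z^d$, and none if $q\ge2^{i_d+1}$. For $q<2^{i_d+1}$ the product is $O(2^{i_d}/q+2^{|i|}/q^2)$. Therefore, for $Q\ge1$,
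\begin{gather}
\sum_{k\in C(V,i)}w(k)\lesssim1,\label{eq:cell}\\
\sum_{k\in C(V,i)}w(k)\,\#\{q\ge Q:\ q\mid g_k\}\lesssim(1+i_d)\,2^{-(i_1+\dots+i_{d-1})}+Q^{-1}.\label{eq:cell2}
\end{gather}
For $Q=1$, the sum of the right-hand side of \eqref{eq:cell2} over $|i|=n$ is $O((1+n)^{d-1})$, because $d\ge2$. This gives the first three bounds.

The cell $C(V,i)$ is contained in $\Omega_V$ as soon as $i_1$, all differences $i_{j+1}-i_j$, and $\log_2T-|i|$ exceed $\log_2\Lambda$ by a suitable constant. Only $O(\Lambda^{d-1}\log\Lambda)$ other cells meet $K$, and \eqref{eq:cell} applies to them.

Finally, the lattice points of $\Omega_V$ lie in cells with $2^{i_1}\gtrsim\Lambda$. By \eqref{eq:cell2} with $Q=\Lambda$, those with $g_k>\Lambda$ have total weight $O(\Lambda^{d-1})$.
\end{proof}

Recall $\Phi_k$ from \eqref{eq:Phi}, and write $\|\Phi_k\|_1=\int_0^1|\Phi_k|$. By Lemma~\ref{lem:fourier} and \eqref{eq:mult}, the $m$th term of $\Phi_k$ is $O(w(k)/m^2)$.

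\begin{lemma}\label{lem:avg}
We have
\[
\sum_{k\in K}c_k=o(\Lambda^d),\qquad\sum_{k\in K_+^*}\frac{\varphi(g_k)}{g_k}\|\Phi_k\|_1=(\gamma+o(1))\Lambda^d .
\]
\end{lemma}

\begin{proof}
Fix $V$ and the signs of $\xi_1,\dots,\xi_d$. Let $\omega$ equal $|\xi_1\cdots\xi_d|^{-1}$ on the corresponding part of $\Omega_V$, and $0$ elsewhere. We first show that, for almost periodic $p$,
\begin{equation}\label{eq:avg}
\sum_k\omega(k)p(k)=\big(\cM(p)+o(1)\big)\frac{\Lambda^d}{(d!)^2}.
\end{equation}
The substitution $t_j=\log|\xi_j|$ gives $\int\omega\sim\Lambda^d/(d!)^2$. Moreover,
\[
\sum_k\sup_{|z|\le\sqrt d}|\omega(k+z)-\omega(k)|=o(\Lambda^d).
\]
Indeed, away from the boundary of the support, the relative change of $\omega$ is $O(1/\Lambda)$. The points near the boundary lie in $O(\Lambda^{d-1})$ dyadic boxes in the coordinates $\xi_j$, and each such box contributes $O(1)$.

This proves \eqref{eq:avg} for $p=1$. For a non-trivial character $p$, choose a coordinate vector $z$ with $p(z)\ne1$. Then
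\[
(1-p(z))\sum_k\omega(k)p(k)=\sum_k(\omega(k)-\omega(k-z))p(k)=o(\Lambda^d).
\]
Uniform approximation now gives \eqref{eq:avg} in general.

By Lemma~\ref{lem:count}, we may replace $K$ and $K^*$ by $\bigcup_V\Omega_V\cap\Z^d$. Apply \eqref{eq:asy} and \eqref{eq:avg} with $p=\widehat\nu_V$. The main terms cancel, since $\xi_1\cdots\xi_d$ is positive for exactly half of the sign choices. This is the first assertion.

Condition \eqref{eq:cone} passes to multiples of $k$. Inserting \eqref{eq:asy} in \eqref{eq:Phi}, we get on $\Omega_V$
\begin{equation}\label{eq:norm}
\|\Phi_k\|_1=\frac{p_V(k)}{|\xi_1\cdots\xi_d|}+O(w(k)/\Lambda).
\end{equation}
Write $\varphi(g)/g=\sum_{q\mid g}\mu(q)/q$. The terms with $q>Q$ add up to at most $\tau(g)/Q$ in modulus, so their total contribution is $O(\Lambda^d/Q)$. For each $q\le Q$, apply \eqref{eq:avg} to $\1_{\{q\mid g_k\}}p_V(k)$, whose mean is $q^{-d}\cM(p_V(q\,\cdot))$. Sum over $V$ and the $2^d$ sign choices, and let $Q\to\infty$. Since $\|\Phi_{-k}\|_1=\|\Phi_k\|_1$, restricting to $K_+^*$ halves the result.
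\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pos}]
Lemma~\ref{lem:avg} shows that $\gamma\ge0$. Clearly $\gamma=0$ if all $\nu_V$ vanish.

Suppose $\nu_V\ne0$. Taking the first Fourier coefficient in $t$ gives $p_V\ge(2\pi)^{-d-1}|\widehat\nu_V|$. Also $\cM(|\widehat\nu_V|^2)=\sum_v\nu_V(\{v\})^2>0$. Hence $\cM(p_V)>0$. We have $\varphi(g)/g\ge1/\tau(g)$, and $p_V$ is bounded. With sums over $K^*\cap\Omega_V$, relation \eqref{eq:avg} and the Cauchy--Schwarz inequality yield
\[
\Lambda^{2d}\lesssim\Big(\sum w(k)p_V(k)\Big)^2\lesssim\sum\tau(g_k)w(k)\ \sum\frac{\varphi(g_k)}{g_k}w(k)p_V(k).
\]
By Lemmas~\ref{lem:count} and \ref{lem:avg} and by \eqref{eq:norm}, the right-hand side is $O((\gamma+o(1))\Lambda^{2d})$. Thus $\gamma>0$.
\end{proof}

\subsection{Vanishing small values}
Fix $\vep\in(0,1)$. Fix also a smooth even function $\chi:\R\to[0,1]$ which equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. We put $\delta_k=w(k)/(\vep u)$ and define the large part of $D_N$ by
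\begin{equation}\label{eq:R}
R=\sum_{k\in K}\sum_{l\in\Z}c_k\,\chi(y/\delta_k)\frac{e(Ny)-1}{2\pi\ii y},\qquad y=k\cdot\alpha+l .
\end{equation}

\begin{proposition}\label{prop:small}
We have $\limsup_{N\to\infty}\E(D_N-R)^2/(u\Lambda^d)\lesssim\vep$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:count}, the frequencies $|k|>N^3$ contribute $O(N^{-3}L^{d-1})$ to $\|f\|_2^2$. The maps $\alpha\mapsto n\alpha$ preserve Lebesgue measure, so these frequencies contribute $o(1)$ to $D_N$ in $L^2$. We omit them.

Let $\rho$ be the Fourier transform of $\chi$. It is an even Schwartz function with integral $1$. We can write
\[
D_N-R=\sum_{|k|\le N^3}c_k\sum_{n\in\Z}E_k(n)\,e(nk\cdot\alpha),
\]
where
\[
E_k(n)=\1_{[1,N]}(n)-\1_K(k)\int_{-n\delta_k}^{(N-n)\delta_k}\rho(s)\,ds .
\]
Let $\ell_k=1/\delta_k$ for $k\in K$, and $\ell_k=N$ otherwise. In both cases
\[
|E_k(n)|\lesssim(1+|n|/\ell_k)^{-2}+(1+|n-N|/\ell_k)^{-2}.
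\]
Hence $\sum_{n\in q\Z}|E_k(n)|\lesssim1+\ell_k/q$ for every $q\ge1$.

The mean of $D_N-R$ comes from $n=0$. For $k\in K$ we have $E_k(0)=-\frac12+O(\ell_k/N)$. By Lemmas~\ref{lem:count} and \ref{lem:avg}, the mean equals
\[
-\tfrac12\sum_{k\in K}c_k+O(\#K/T)=o(\Lambda^d).
\]
Its square is $o(u\Lambda^d)$.

We turn to the variance. Terms with non-collinear $k,k'$ are uncorrelated. Let $k=\pm mk_0$ and $k'=\pm m'k_0$, with $k_0$ primitive and $1\le m'\le m$. The equation $nm=\pm n'm'$ forces $n'$ to be a multiple of $m/\gcd(m,m')$. So the covariance of the two terms is
\[
O\big(w(k)w(k')\,[1+\ell_{k'}\gcd(m,m')/m]\big).
\]
By \eqref{eq:mult}, the first summand in the bracket contributes $O(L^2\sum_{k_0}w(k_0)^2)=O(L^2)$ in total. For the second, we use $w(k)\le2(m'/m)w(k')$ and
\[
\sum_{m\ge m'}\frac{\gcd(m,m')}{m^2}\le\sum_{q\mid m'}\frac1q\sum_{j\ge m'/q}\frac1{j^2}\le\frac{2\tau(m')}{m'}.
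\]
Its total contribution is therefore bounded by a constant times
\[
\sum_{k'}\tau(g_{k'})w(k')^2\ell_{k'}\lesssim\vep u\Lambda^d+\frac NT\Lambda^{d-1},
\]
where we used Lemma~\ref{lem:count}. Since $N/T=u$ and $L^2\le u$, the proposition follows.
\end{proof}

\subsection{Clusters and anti-clustering}
We group the pairs $(k,l)$ in \eqref{eq:R} into multiples of primitive vectors. By \eqref{eq:mult}, $mk\in K$ implies $k\in K$. Hence
\[
R=\sum_{k\in K_+}Y_k,\qquad Y_k=\sideset{}{'}\sum_lZ_k(y,Ny),\qquad y=k\cdot\alpha+l .
\]
Here the prime restricts the sum to $l$ coprime to $g_k$, and
\[
Z_k(y,t)=\sum_{m\ne0:\ mk\in K}c_{mk}\,\chi\Big(\frac{my}{\delta_{mk}}\Big)\frac{e(mt)-1}{2\pi\ii my}.
\]
The function $Z_k$ is real, odd in $y$, periodic in $t$, and zero for $|y|>\delta_k$. As $\delta_k<1/2$, at most one $l$ contributes to $Y_k$.

Let $A_k$ be the event that $|k\cdot\alpha+l|\le\delta_k$ for some $l$ coprime to $g_k$. Any $g_k$ consecutive integers contain $\varphi(g_k)$ admissible values of $l$. So for integrable $h$,
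\begin{equation}\label{eq:int}
\E\sideset{}{'}\sum_lh(k\cdot\alpha+l)=\frac{\varphi(g_k)}{g_k}\int_\R h(y)\,dy .
\end{equation}
In particular $\P(A_k)\le2\delta_k$. Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:mass}
\sum_{k\in K}\delta_k\lesssim\frac{\Lambda^d}{\vep u},\qquad\sum_{k\in K\setminus K^*}\delta_k=o\Big(\frac{\Lambda^d}u\Big).
\end{equation}

The anti-clustering condition takes the form
\begin{equation}\label{eq:ac}
\P(A_k\cap A_{k'})\le4\delta_k\delta_{k'},\qquad k\ne k'\text{ in }K_+^* .
\end{equation}
For non-collinear vectors this holds because $(k\cdot\alpha/g_k,\,k'\cdot\alpha/g_{k'})$ is uniform on $\T^2$. Collinear vectors can be written $k=gk_0$ and $k'=g'k_0$ with $g\ne g'$ and $g,g'\le\Lambda$. On $A_k\cap A_{k'}$ we would have $|g'l-gl'|\le2\Lambda/(\vep u)<1$. This is impossible for the distinct reduced fractions $l/g$ and $l'/g'$, so the intersection is empty.

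Next we compute the large deviations of single clusters. Put $\vep'=\vep^{1/(2d+2)}$.

\begin{proposition}\label{prop:cluster}
For $z\in[\frac12,2]$ and $\lambda\in\R$,
\begin{gather}
\limsup_{N\to\infty}\Big|\frac u{\Lambda^d}\sum_{k\in K_+^*}\P(Y_k>zu)-\frac\gamma z\Big|\lesssim\vep',\label{eq:cl1}\\
\limsup_{N\to\infty}\Big|\frac u{\Lambda^d}\sum_{k\in K_+^*}\frac{\varphi(g_k)}{g_k}\int_0^1\!\!\int_\R\big(\ex^{\ii\lambda Z_k(y,t)/u}-1\big)\,dy\,dt+\pi\gamma|\lambda|\Big|\lesssim_\lambda\vep'.\label{eq:cl2}
\end{gather}
\end{proposition}

\begin{proof}
Substitute $y=w(k)s/u$ and write $Z_k(y,t)/u=\Psi_k(s,t)/s$. Then $\Psi_k$ is the series for $\Phi_k/w(k)$ with each term multiplied by a factor in $[0,1]$. In particular it is uniformly bounded.

By \eqref{eq:mult}, the $m$th factor equals $1$ if $\vep|m|^{d+1}|s|\le\frac12$ and $|m|^d\le Tw(k)$. Since $Tw(k)\ge\Lambda/2$, we get
\begin{equation}\label{eq:Psi}
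|\Psi_k(s,t)-\Phi_k(t)/w(k)|\lesssim(\vep|s|)^{1/(d+1)}+\Lambda^{-1/d}.
\end{equation}

By \eqref{eq:int}, $\P(Y_k>zu)$ equals $\varphi(g_k)w(k)/(g_ku)$ times the Lebesgue measure of
\[
\{s:\ \Psi_k(s,Tw(k)s)/s>z\}.
\]
This set is uniformly bounded. For a bounded function $h$ of period $1$ and $M>0$,
\[
\Big|\mathrm{Leb}\{s>0:\ h(Ms)>zs\}-\frac1z\int_0^1h_+\Big|\le\frac1M .
\]
Indeed, both terms lie between the lower and upper Riemann sums, with mesh $1/M$, of the decreasing function $s\mapsto\mathrm{Leb}\{t\in[0,1]:h(t)>zs\}$. We apply this to both signs of $s$ and use \eqref{eq:Psi}. The measure in question is then $\|\Phi_k\|_1/(zw(k))+O(\vep')+o(1)$, uniformly in $k$. Lemmas~\ref{lem:count} and \ref{lem:avg} now give \eqref{eq:cl1}.

Since $Z_k$ is odd in $y$, the double integral in \eqref{eq:cl2} equals
\[
\frac{w(k)}u\int_0^1\!\!\int_\R\big(\cos(\lambda\Psi_k(s,t)/s)-1\big)\,ds\,dt .
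\]
We have $|\cos a-\cos b|\le\min(2,|a^2-b^2|)$. So by \eqref{eq:Psi}, replacing $\Psi_k$ by $\Phi_k/w(k)$ changes the last double integral by $O_\lambda(\vep')+o(1)$. Finally, $\int_\R(1-\cos(a/s))\,ds=\pi|a|$, and the same two lemmas give \eqref{eq:cl2}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ld}}\label{sec:pld}
It suffices to consider an arbitrary sequence $u\in I_N$. Since $\gamma(-f,x)=\gamma(f,x)$, we may take the plus sign.

Let $W$ be the number of $k\in K_+^*$ for which $A_k$ occurs, and let $R^*=\sum_{k\in K_+^*}Y_k$. By \eqref{eq:mass}, $\P(R\ne R^*)=o(\Lambda^d/u)$. For $z>0$,
\[
\Big|\1_{\{R^*>zu\}}-\sum_{k\in K_+^*}\1_{\{Y_k>zu\}}\Big|\le W(W-1).
\]
By \eqref{eq:mass} and \eqref{eq:ac}, the right-hand side has expectation $O((\Lambda^d/(\vep u))^2)$. This is $o(\Lambda^d/u)$, because $u/L^d\to\infty$.

For $\theta\in(0,\frac12)$, the probability $\P(D_N>u)$ lies between
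\[
\P(R>(1+\theta)u)-\P(|D_N-R|>\theta u)
\]
and
\[
\P(R>(1-\theta)u)+\P(|D_N-R|>\theta u).
\]
Relation \eqref{eq:cl1}, Proposition~\ref{prop:small} and Chebyshev's inequality give
\[
\limsup_{N\to\infty}\big|u\Lambda^{-d}\,\P(D_N>u)-\gamma\big|\lesssim\theta+\vep'+\vep/\theta^2 .
\]
Let $\vep\downarrow0$ and then $\theta\downarrow0$. \qed

\subsection{Proof of Theorem~\ref{thm:cauchy}}\label{sec:pcauchy}
Take $u=L^d$, so that $\Lambda\sim L$. By approximation in $L^1$, we may assume that the law of $\alpha$ in the theorem has a smooth density $\psi$. Recall that $\E$ still refers to the uniform law. In Steps 1--4, constants may also depend on $\vep$, $\lambda$ and $\psi$. By \eqref{eq:mass}, $\sum_{k\in K}\delta_k\lesssim1$.

\subsubsection*{Step 1: The two times of a cluster}
For $k\in K^*_+$, define
\[
a(k)=\log(|k|/\delta_k),\qquad b(k)=\log(N|k|).
\]
Then $0<a(k)<b(k)\le2L$.

On a cell $C(V,i)$, each of $a(k)$, $b(k)$ and $b(k)-a(k)$ is, up to a bounded error, an affine function of $i$. In each case the coefficient of $i_d$ is a non-zero constant. Hence, by \eqref{eq:cell}, for any interval $I$,
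\begin{equation}\label{eq:level}
\sum\big\{\delta_k:\ a(k),\ b(k)\text{ or }b(k)-a(k)\text{ lies in }I\big\}\lesssim(1+|I|)/L .
\end{equation}

Put $\Delta=L^{1/4}$ and $J=\lceil2\sqrt L\rceil$. Consider the \emph{windows}
\[
[(j-1)\sqrt L+\Delta,\ j\sqrt L-\Delta],\qquad1\le j\le J .
\]
Let $K'$ consist of those $k\in K_+^*$ for which $a(k)$ and $b(k)$ lie in two different windows. Denote their indices by $j_1(k)<j_2(k)$. By \eqref{eq:mass} and \eqref{eq:level},
\begin{equation}\label{eq:disc}
\sum_{k\in K_+\setminus K'}\delta_k=o(1).
\end{equation}
The sets $\cA_j=\{k\in K':j_1(k)=j\}$ and $\cB_j=\{k\in K':j_2(k)=j\}$ are disjoint. Again by \eqref{eq:level},
\begin{equation}\label{eq:win}
\sum_{k\in\cA_j\cup\cB_j}\delta_k\lesssim L^{-1/2}.
\end{equation}

\subsubsection*{Step 2: Smooth cluster functionals}
For $k\in K'$, let
\[
h_k(y,t)=\big(1-\chi(Ly/\delta_k)\big)\big(\ex^{\ii\lambda Z_k(y,t)/u}-1\big),\qquad\bar h_k(y)=\int_0^1h_k(y,t)\,dt .
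\]
These functions are smooth and vanish for $|y|>\delta_k$. They satisfy $|1+h_k|\le1$ and $|1+\bar h_k|\le1$.

On the support of $h_k$ we have $|y|\ge\delta_k/(2L)$, so only terms with $|m|\le2L$ occur in $Z_k$. Termwise differentiation gives
\begin{equation}\label{eq:lip}
|\partial_yh_k|\lesssim L^2/\delta_k,\qquad|\partial_th_k|\lesssim L^2 .
\end{equation}

With $y=k\cdot\alpha+l$, put
\[
H_k=\sideset{}{'}\sum_lh_k(y,Ny),\qquad\bar H_k=\sideset{}{'}\sum_l\bar h_k(y),\qquad\sigma_k=\E\bar H_k .
\]
Both $H_k$ and $\bar H_k$ are bounded in modulus by $2\cdot\1_{A_k}$. By \eqref{eq:int} and the oddness of $Z_k$, the number $\sigma_k$ is real and non-positive.

The cutoff $\chi(Ly/\delta_k)$ is non-zero for some $k$ with probability $O(1/L)$. Together with \eqref{eq:disc}, this shows that
\begin{equation}\label{eq:prod}
\ex^{\ii\lambda R/u}=\prod_{k\in K'}(1+H_k)\quad\text{with probability }1-o(1).
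\end{equation}
For the same two reasons, $\sum_{k\in K'}\sigma_k$ differs by $o(1)$ from the sum over $K_+^*$ in \eqref{eq:cl2}.

\subsubsection*{Step 3: The telescoping sum}
For $0\le j\le J$, define, with products over $k\in K'$,
\[
M_j=\psi\prod_{j_2(k)\le j}(1+H_k)\prod_{j_1(k)\le j<j_2(k)}(1+\bar H_k)\prod_{j_1(k)>j}\ex^{\sigma_k}.
\]
Then
\begin{equation}\label{eq:tele}
\E\Big[\psi\prod_{k\in K'}(1+H_k)\Big]-\exp\Big(\sum_{k\in K'}\sigma_k\Big)=\sum_{j=1}^J\E(M_j-M_{j-1}).
\end{equation}
Let $U_j$ be the product of $\psi$ and of those factors of $M_j$ with $k\notin\cA_j\cup\cB_j$. Then $|U_j|\le\sup\psi$, and
\[
M_j-M_{j-1}=U_j\Big[\prod_{\cB_j}(1+H_k)\prod_{\cA_j}(1+\bar H_k)-\prod_{\cB_j}(1+\bar H_k)\prod_{\cA_j}\ex^{\sigma_k}\Big].
\]

For complex numbers with $|1+z_i|\le1$, one has
\[
\Big|\prod_i(1+z_i)-1-\sum_iz_i\Big|\le\sum_{i<i'}|z_iz_{i'}| .
\]
We apply this to both terms in the bracket, noting that $\ex^{\sigma_k}-1=\sigma_k+O(\delta_k^2)$. By the anti-clustering bound \eqref{eq:ac} and by \eqref{eq:win},
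\begin{equation}\label{eq:lin}
\E(M_j-M_{j-1})=\E(U_jX_j)+O(1/L),
\end{equation}
where
\[
X_j=\sum_{k\in\cB_j}(H_k-\bar H_k)+\sum_{k\in\cA_j}(\bar H_k-\sigma_k).
\]
Since $J=O(\sqrt L)$, the errors in \eqref{eq:lin} add up to $o(1)$.

\subsubsection*{Step 4: Separation of scales}
Fix $j$ and put $r=\exp(-(j-1)\sqrt L-\Delta/2)$. Let $\eta$ be uniform on $[0,r]^d$ and independent of $\alpha$. For a function $X$ on $\T^d$, write $\widetilde X(\alpha)$ for the average of $X(\alpha+\eta)$ over $\eta$. By translation invariance,
\begin{equation}\label{eq:shift}
\E(U_jX_j)=\E(U_j\widetilde X_j)+\E\big[(U_j(\alpha+\eta)-U_j(\alpha))\,X_j(\alpha+\eta)\big].
\end{equation}
We show that $U_j$ hardly changes at scale $r$, while $X_j$ averages out.

By \eqref{eq:lip}, the functions $H_k$ and $\bar H_k$ have Lipschitz constants $O(L^2\ex^{b(k)})$ and $O(L^2\ex^{a(k)})$, respectively. For the non-constant factors of $U_j$, the relevant time $b(k)$ or $a(k)$ lies in a window before the $j$th. Such a factor can change only if $\alpha$ or $\alpha+\eta$ belongs to $A_k$. With $W$ as in Section~\ref{sec:pld}, we obtain
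\[
|U_j(\alpha+\eta)-U_j(\alpha)|\lesssim L^2\ex^{-\Delta/2}\big(1+W(\alpha)+W(\alpha+\eta)\big).
\]
Also $|X_j|\lesssim1+W$, and $\E W^2\lesssim1$ by \eqref{eq:ac}. So the last term in \eqref{eq:shift} is $O(L^2\ex^{-\Delta/2})$.

Next let $k\in\cB_j$. The function $G(y,t)=\int_0^t(h_k(y,s)-\bar h_k(y))\,ds$ is periodic in $t$ and vanishes for $|y|>\delta_k$. It satisfies $|G|\lesssim1$ and $|\partial_yG|\lesssim L^2/\delta_k$. Choose a coordinate $k_i$ with $|k_i|\ge|k|/\sqrt d$. Then
\[
H_k-\bar H_k=\frac1{Nk_i}\frac\partial{\partial\alpha_i}\sideset{}{'}\sum_lG(y,Ny)-\frac1N\sideset{}{'}\sum_l(\partial_yG)(y,Ny).
\]
By \eqref{eq:int}, the two primed sums have $L^1$ norms $O(\delta_k)$ and $O(L^2)$. Averaging over $\eta$ turns the derivative into a difference quotient with step $r$. Hence
\[
\E\big|(H_k-\bar H_k)^\sim\big|\lesssim\delta_k\Big(\frac{\ex^{-b(k)}}r+L^2\ex^{a(k)-b(k)}\Big)\lesssim L^2\ex^{-\Delta/2}\delta_k .
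\]

Finally let $k\in\cA_j$ and $k_0=k/g_k$. The function $\bar H_k-\sigma_k$ is a Fourier series in $e(nk_0\cdot\alpha)$, $n\ne0$, with coefficients bounded by $4\delta_k$. Averaging over $\eta$ multiplies the $n$th coefficient by $O(\min(1,(r|nk_0|)^{-1}))$. Since $g_k\le L$,
\[
\E\big|(\bar H_k-\sigma_k)^\sim\big|^2\lesssim\frac{\delta_k^2}{r|k_0|}\le L\,\delta_k\frac{\ex^{-a(k)}}r\le L\,\ex^{-\Delta/2}\delta_k .
\]
These functions are orthogonal for different directions $k_0$, and each direction occurs at most $L$ times in $\cA_j$. Their sum therefore has $L^2$ norm $O(L\ex^{-\Delta/4})$.

Altogether $\E(U_jX_j)=O(L^2\ex^{-\Delta/4})$, uniformly in $j$. By \eqref{eq:lin}, the right-hand side of \eqref{eq:tele} tends to $0$.

\subsubsection*{Step 5: Conclusion}
From \eqref{eq:prod}, \eqref{eq:tele} and \eqref{eq:cl2}, we obtain
\[
\limsup_{N\to\infty}\big|\E[\psi\,\ex^{\ii\lambda R/u}]-\ex^{-\pi\gamma|\lambda|}\big|\le C\vep',
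\]
where $C$ does not depend on $\vep$. Proposition~\ref{prop:small} gives $\limsup_N\E|D_N-R|/u\le C\sqrt\vep$. Letting $\vep\downarrow0$ completes the proof. \qed

\end{document}
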